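\documentclass[a4paper,oneside,11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[subsection]
\newtheorem*{Pb}{Problem}
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Exe}[Def]{Example}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Par}[Def]{}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\Fab{F^{\mathrm{ab}}}
\newcommand\Br{\operatorname{Br}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\res{\operatorname{res}}
\newcommand\cores{\operatorname{cores}}

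\title{Bass--Tate transfers and abelian splitting fields of torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chernousov, Gille and Reichstein asked whether every torsor under a connected linear algebraic group, defined over an algebraically closed field of characteristic zero, is split by a finite abelian extension. We prove that this is true for every group without a factor of type $E_8$. The previous result for these groups, due to Tits, gives a solvable extension. For all connected groups, $E_8$ included, we prove that every torsor acquires a zero-cycle of degree one over a finite abelian extension. The main tool is a norm relation between transfers in Milnor K-theory. As an application, an absolutely simple group not of type $E_8$ over any field of characteristic zero is split by a metabelian extension.
\end{abstract}

{\small\noindent\textbf{\textit{MSC---}} 11E72, 12G05, 19D45, 20G15}

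\tableofcontents

\section{Introduction}
\subsection{Current work}

In \cite{Tit92}, Tits studied the field extensions that split a simple algebraic group. He proved that a solvable extension always suffices, provided that the group is not of type $E_8$ (see \emph{loc. cit.} Th\'eor\`eme 2). His work led Chernousov, Gille and Reichstein to the following problem \cite[Problem 1.2]{CGR06}.

\begin{Pb}
Let $G$ be a connected linear algebraic group over an algebraically closed field $k$ of characteristic zero, let $F/k$ be a field extension and let $\xi\in H^1(F,G)$. Is $\xi$ split (i) by a finite abelian extension of $F$, or (ii) by a finite solvable extension of $F$?
\end{Pb}

Tits' theorem answers (ii) away from $E_8$. Towards (i), it is shown in \cite{CGR06} that, for $F/k$ finitely generated, $\xi$ comes from a torsor over a projective variety after a suitable abelian extension. Such a class need not be trivial. A positive answer to (i) would follow from Steinberg's theorem \cite{Ste65} if the maximal abelian extension $\Fab$ had cohomological dimension at most $1$. This last assertion is conjectural; it is discussed in \cite{CGR06}, together with the conjectures of Bogomolov and K\"onigsmann that it implies.

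We answer (i) for all the types covered by Tits' theorem.

\begin{introthm}{1}[see Theorem \ref{Main}]
Let $k$ be an algebraically closed field of characteristic zero and $G$ a connected linear algebraic group over $k$ without a factor of type $E_8$. For any field extension $F/k$, every $G$-torsor over $F$ is split by a finite abelian extension of $F$.
\end{introthm}

For $\mathrm{PGL}_n$, this is a consequence of the Merkurjev--Suslin theorem, and for $\mathrm{SO}_n$ it is elementary. The difficulty appears with the adjoint groups of type $D_n$, $E_6$ and $E_7$. There one first kills a Brauer class by a Kummer extension $L/F$. The remaining obstruction, a quadratic form or a Rost invariant, is only defined over $L$. Killing it by roots of elements of $L$ produces an extension which is in general not abelian over $F$. Our main observation is that roots of elements of $F$ are enough, if we allow roots of higher order.

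\begin{introthm}{2}[see Theorem \ref{Vanishing}]
Let $F$ be a field of characteristic zero containing all roots of unity, and let $L/F$ be a finite abelian extension of exponent $2$ or $3$. For any $n\geq 2$ and $m\geq 1$, the restriction map
\[H^n(L,\ZZ/m)\to H^n(\Fab,\ZZ/m)\]
is zero.
\end{introthm}

The proof starts from a lemma of Bass and Tate \cite{BT73}, extended to cubic extensions by Merkurjev \cite{Mer83}: if $[E:F]\leq 3$, then $K_2(E)$ is generated by the symbols with one entry in $F$. This fails for multiquadratic extensions (see Becher \cite{Bec02}). Using transfers and a classical norm relation, we show that it remains true up to an explicit integer factor. The roots of unity then absorb this factor in Galois cohomology.

The method also applies to outer forms.

\begin{introthm}{3}[see Theorem \ref{QuasiSplit} and Corollary \ref{Metabelian}]
Let $F$ be a field of characteristic zero and $G$ an absolutely almost simple $F$-group, not of type $E_8$.
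\begin{enumerate}
\item If $F$ contains all roots of unity, then $G$ becomes quasi-split over a finite abelian extension of $F$.
\item In general, $G$ is split by a finite Galois extension of $F$ with metabelian Galois group.
\end{enumerate}
\end{introthm}

We do not settle (i), or even (ii), for $E_8$. What we prove without any restriction on the type is the analogue of (i) for zero-cycles.

\begin{introthm}{4}[see Theorem \ref{ZeroCycle}]
Let $k$ be an algebraically closed field of characteristic zero and $G$ a connected linear algebraic group over $k$. For any field extension $F/k$, every $G$-torsor over $F$ has a zero-cycle of degree one over some finite abelian extension of $F$.
\end{introthm}

Serre asked whether a torsor with a zero-cycle of degree one is trivial \cite[\S2.4]{Ser95}. By Theorem 4, a positive answer for the split group of type $E_8$ alone would give (i) in full (Corollary \ref{Serre}). The use of the invariants of Rost and Semenov to link Serre's question with (ii) is due to Reichstein \cite{Rei25}. Theorem 2 is what allows us to stay inside $\Fab$.

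\subsection*{Outline of the paper}

In Section \ref{SecK}, we recall the transfers in Milnor K-theory and extend the Bass--Tate lemma to abelian extensions of exponent $2$ or $3$.

In Section \ref{SecH}, we translate this result to Galois cohomology and prove Theorem 2.

In Section \ref{SecG}, we treat the simple groups type by type and deduce Theorem 1.

In Section \ref{SecE8}, we consider the type $E_8$ and prove Theorem 4.

In Section \ref{SecApp}, we obtain uniform bounds, abelian points on projective homogeneous varieties and metabelian splitting fields.

\subsection{Notation}

All fields have characteristic zero. Algebraic extensions of a field $F$ are taken in a fixed algebraic closure $\overline F$, and $\Fab$ is the maximal abelian extension of $F$. If $F$ contains all roots of unity, then $\Fab$ is generated by the elements $\sqrt[m]{a}$ with $a\in F^\times$ and $m\geq1$.

We write $K_2(F)$ for the second Milnor K-group, $\Br(F)$ for the Brauer group, $W(F)$ for the Witt ring and $I(F)$ for its fundamental ideal. All these groups are written additively. Cohomology means Galois cohomology.

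The \emph{factors} of a connected linear algebraic group $G$ over an algebraically closed field are the simple factors of the adjoint group of $G/R_u(G)$, where $R_u(G)$ is the unipotent radical. A torsor is \emph{split} by a field if it has a point over that field. A variety with a point over $\Fab$ has a point over a finite abelian extension of $F$; we use this without further mention.

\section{Transfers in Milnor K-theory}\label{SecK}

\subsection{The Bass--Tate lemma}

\begin{Par}{\sc Transfers.}\label{Transfers}
A finite extension $L/E$ induces a restriction map $\res_{L/E}:K_2(E)\to K_2(L)$ and a transfer map $\Tr_{L/E}:K_2(L)\to K_2(E)$ (see \cite{BT73} and \cite[\S7.3]{GS17}). We need one case of the base change formula for these maps. If $L/E$ is Galois with group $H$, then
\[\res_{L/E}\circ\Tr_{L/E}=\sum_{h\in H}h\]
as endomorphisms of $K_2(L)$.
\end{Par}

\begin{Def}
For a field extension $L/F$, we denote by $D(L/F)$ the subgroup of $K_2(L)$ generated by the symbols $\{a,y\}$ with $a\in F^\times$ and $y\in L^\times$.
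\end{Def}

The next lemma is known (see \cite{BT73} and \cite{Mer83}); we include its short proof.

\begin{Lem}\label{BassTate}
If $[E:F]\leq 3$, then $K_2(E)=D(E/F)$.
\end{Lem}
\begin{proof}
Consider a symbol $\{x,y\}$, where we may assume $x\notin F$. The four elements $1,x,y,xy$ are linearly dependent over $F$. Thus $y(cx+d)=ax+b$ for some $a,b,c,d\in F$, not all zero. Since $1$ and $x$ are linearly independent, neither side vanishes. By bilinearity, it suffices to show that $\{x,ax+b\}\in D(E/F)$ whenever $(a,b)\neq(0,0)$.

This is clear if $a=0$. If $b=0$, then $\{x,ax\}=\{x,-a\}$. If $ab\neq0$, the Steinberg relation $\{-ax/b,\,1+ax/b\}=0$ gives
\[\{x,ax+b\}=\{x,b\}-\{-a/b,\,1+ax/b\}.\qedhere\]
\end{proof}

\subsection{Elementary extensions}

\begin{Def}
Let $\ell\in\{2,3\}$. A finite extension is \emph{$\ell$-elementary} if it is Galois with group $(\ZZ/\ell)^r$ for some $r\geq0$. It is \emph{elementary} if it is $2$-elementary or $3$-elementary.
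\end{Def}

The identity \eqref{NormRelation} below is a classical norm relation, familiar from the arithmetic of multiquadratic number fields (see \cite{BFHP22}).

\begin{Pro}\label{Elementary}
Let $L/F$ be an $\ell$-elementary extension of degree $\ell^r$, with $r\geq1$. Then
\[\ell^{r-1}K_2(L)\subset D(L/F).\]
\end{Pro}
\begin{proof}
Put $\Gamma=\Gal(L/F)$. For a subgroup $H\subset \Gamma$, put $N_H=\sum_{h\in H}h\in\ZZ[\Gamma]$. The identity of $\Gamma$ belongs to $(\ell^r-1)/(\ell-1)$ subgroups of index $\ell$. Any other element belongs to $c=(\ell^{r-1}-1)/(\ell-1)$ of them. The difference of these two numbers is $\ell^{r-1}$, so that
\begin{equation}\label{NormRelation}
\ell^{r-1}=\sum_{[\Gamma:H]=\ell}N_H-c\,N_\Gamma\qquad\text{in }\ZZ[\Gamma].
\end{equation}
Let $\alpha\in K_2(L)$, and let $H$ be a subgroup of index $1$ or $\ell$. By \ref{Transfers}, we have
\[N_H\alpha=\res_{L/L^H}\big(\Tr_{L/L^H}\alpha\big).\]
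Since $[L^H:F]\leq3$, Lemma \ref{BassTate} gives $\Tr_{L/L^H}\alpha\in D(L^H/F)$. Hence $N_H\alpha\in D(L/F)$. We conclude by applying \eqref{NormRelation} to $\alpha$.
\end{proof}

\section{Galois cohomology of elementary extensions}\label{SecH}

In this section, $F$ is a field containing all roots of unity.

\subsection{Symbols}

\begin{Par}\label{Symbols}
We fix a compatible system of primitive roots of unity, and use it to identify $\mu_m^{\otimes j}$ with $\ZZ/m$. Let $E/F$ be an extension and $x,y\in E^\times$. We write $(x)\in H^1(E,\ZZ/m)$ for the Kummer class of $x$, and $(x,y)_m$ for the image of $(x)\cup(y)$ under the isomorphism between $H^2(E,\ZZ/m)$ and the $m$-torsion of $\Br(E)$. Up to a sign convention, $(x,y)_m$ is the class of the symbol algebra of degree $m$. The following facts are standard (see \cite[Chapter 4]{GS17}):
\begin{enumerate}
\item[(a)] the rule $\{x,y\}\mapsto(x,y)_m$ defines a homomorphism $K_2(E)\to\Br(E)$;
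\item[(b)] the class $(x,y)_m$ is split by $E(\sqrt[m]{x})$;
\item[(c)] for any $N\geq1$, we have $(x,y)_m=N\cdot(x,y)_{Nm}$.
\end{enumerate}
\end{Par}

We use the surjectivity part of the norm residue theorem. It is due to Merkurjev and Suslin in degree $2$ \cite{MS82}, and to Rost and Voevodsky in general \cite{Voe03,Voe11}.

\begin{The}\label{NormResidue}
For any extension $E/F$ and any $n,m\geq1$, the group $H^n(E,\ZZ/m)$ is generated by the classes $(x_1)\cup\dots\cup(x_n)$ with $x_i\in E^\times$.
\end{The}

\subsection{Restriction to the maximal abelian extension}

\begin{The}\label{Vanishing}
Let $L/F$ be an elementary extension. The following restriction maps are zero:
\begin{enumerate}
\item $\Br(L)\to\Br(\Fab)$;
\item $H^n(L,\ZZ/m)\to H^n(\Fab,\ZZ/m)$, for $n\geq2$ and $m\geq1$;
\item $H^3(L,\QQ/\ZZ(2))\to H^3(\Fab,\QQ/\ZZ(2))$;
\item $I^2(L)\to W(\Fab)$.
\end{enumerate}
\end{The}
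\begin{proof}
Let $x,y\in L^\times$ and $m\geq1$. We first show that $\Fab$ splits $(x,y)_m$. By Proposition \ref{Elementary} (or trivially, if $L=F$), there are an integer $N\geq1$ and elements $a_i\in F^\times$, $y_i\in L^\times$ such that
\[N\{x,y\}=\sum_i\{a_i,y_i\}\]
in $K_2(L)$. We apply the homomorphism \ref{Symbols}(a) for the integer $Nm$. By \ref{Symbols}(c), we get
\[(x,y)_m=N\cdot(x,y)_{Nm}=\sum_i(a_i,y_i)_{Nm}.\]
The field $\Fab$ contains $L$ and an $Nm$-th root of each $a_i$. It therefore splits the right-hand side, by \ref{Symbols}(b).

Thus $(x)\cup(y)$ vanishes in $H^2(\Fab,\ZZ/m)$. Assertions 1 and 2 now follow from Theorem \ref{NormResidue}, and 3 follows from 2 by taking the colimit over $m$. Finally, $I^2(L)$ is additively generated by the $2$-fold Pfister forms. These are the norm forms of the quaternion algebras over $L$, so they become hyperbolic over $\Fab$ by 1.
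\end{proof}

\begin{Exe}
Roots of higher order cannot be avoided in Theorem \ref{Vanishing}. Take $F=\CC((s))((t))$ and $L=F(\sqrt s,\sqrt t)$. The class $(\sqrt s,\sqrt t)_2\in\Br(L)$ is nonzero, although every element of $F$ is a square in $L$. In particular $K_2(L)\neq D(L/F)$ (compare \cite{Bec02}). On the other hand, this class equals $(s,\sqrt t)_4$, so it is split by $L(\sqrt[4]{s})$.
\end{Exe}

To apply Theorem \ref{Vanishing}, we must kill the primary invariants of a torsor by an extension which is elementary, and not merely abelian. The next lemma provides such extensions.

\begin{Lem}\label{FirstStep}
\begin{enumerate}
\item Let $E/F$ be an extension of degree at most $3$, let $\ell\in\{2,3\}$ and let $\alpha\in H^2(E,\ZZ/\ell)$. There is an $\ell$-elementary extension $L/F$ such that $\alpha$ vanishes over $EL$.
\item Every class in $H^3(F,\ZZ/4)$ vanishes over some $2$-elementary extension of $F$.
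\end{enumerate}
\end{Lem}
\begin{proof}
1. By Theorem \ref{NormResidue} and Lemma \ref{BassTate}, we can write $\alpha=\sum_i(a_i)\cup(y_i)$ with $a_i\in F^\times$. We take for $L$ the extension of $F$ generated by the $\sqrt[\ell]{a_i}$.

2. By Theorem \ref{NormResidue}, the class is a finite sum of terms $(a)\cup(b)\cup(c)$. Over $F(\sqrt a,\sqrt b)$, such a term equals $4\,(\sqrt a)\cup(\sqrt b)\cup(c)=0$. We take the compositum of these fields.
\end{proof}

\section{Abelian splitting fields}\label{SecG}

\subsection{The Tits class and the Rost invariant}

\begin{Par}{\sc Tits class.}\label{TitsClass}
Let $G$ be an absolutely simple adjoint group over a field $F$. There is a quasi-split simply connected $F$-group $G_0$, with center $Z$, such that $G$ is the twist of $G_0/Z$ by a class $\gamma\in H^1(F,G_0/Z)$. For any extension $L/F$, we have an exact sequence of pointed sets
\[H^1(L,G_0)\to H^1(L,G_0/Z)\xrightarrow{\ \delta\ }H^2(L,Z).\]
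So $\gamma_L$ lifts to $H^1(L,G_0)$ if and only if $\delta(\gamma)$ vanishes over $L$ (see \cite[\S31]{KMRT98}).

The center $Z$ is trivial in types $G_2$ and $F_4$, and equals $\mu_2$ in type $E_7$. In type $E_6$, it becomes isomorphic to $\mu_3$ over an extension of degree at most $2$. In types ${}^3D_4$ and ${}^6D_4$, it is the kernel of the norm $R_{E/F}(\mu_2)\to\mu_2$ for a cubic field extension $E/F$.
\end{Par}

\begin{Par}{\sc Rost invariant.}
Let $G_0$ be an absolutely almost simple simply connected group over $F$. The Rost invariant is a map of pointed sets
\[r:H^1(K,G_0)\to H^3(K,\QQ/\ZZ(2)),\]
natural in the extension $K/F$ (see \cite{GMS03}).
\end{Par}

\begin{The}\label{RostKernel}
Let $G_0$ be a quasi-split simply connected group over a field $K$, of type $G_2$, $F_4$, ${}^1E_6$, ${}^2E_6$, $E_7$, ${}^1D_4$, ${}^3D_4$ or ${}^6D_4$. If $\xi\in H^1(K,G_0)$ satisfies $r(\xi)=0$, then $\xi$ is trivial.
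\end{The}
\begin{proof}
For $E_6$ and $E_7$, this is the main theorem of Garibaldi \cite{Gar01}; see also Chernousov \cite{Che03}, who treats ${}^3D_4$ and ${}^6D_4$ as well. For $G_2$ and $F_4$, see \cite[\S\S8--9]{Ser95}. For $\mathrm{Spin}_8$, the Rost invariant is the Arason invariant, and the statement is a well-known consequence of the Arason--Pfister Hauptsatz.
\end{proof}

\subsection{Simple groups}

\begin{The}\label{QuasiSplit}
Let $F$ be a field containing all roots of unity and $G$ an absolutely almost simple $F$-group, not of type $E_8$. Then $G$ is quasi-split over $\Fab$. It is split over $\Fab$ unless it is of type ${}^6D_4$.
\end{The}
\begin{proof}
Outside type ${}^6D_4$, the absolute Galois group of $F$ acts on the Dynkin diagram through a cyclic group. So the second assertion follows from the first. We may assume that $G$ is adjoint. For the classical types, we use the description of $G$ in terms of algebras with involution \cite[\S26]{KMRT98}.

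\smallskip
\emph{Type $A_n$.} There is an extension $L/F$ of degree at most $2$ such that $G_L\simeq\mathrm{PGL}_1(A)$ for a central simple $L$-algebra $A$. By Theorem \ref{Vanishing}(1), the field $\Fab$ splits $A$.

\smallskip
\emph{Type $B_n$.} We have $G\simeq\mathrm{SO}(q)$ with $q=\langle a_1,\dots,a_{2n+1}\rangle$. The elements $-1,a_1,\dots,a_{2n+1}$ are squares in $\Fab$, so $q$ is split over this field.

\smallskip
\emph{Type $C_n$.} We have $G\simeq\mathrm{PGSp}(A,\sigma)$ for a central simple $F$-algebra $A$ with a symplectic involution $\sigma$. The field $\Fab$ splits $A$ by Theorem \ref{Vanishing}(1), and a symplectic involution on a split algebra is hyperbolic.

\smallskip
\emph{Types ${}^1D_n$ and ${}^2D_n$.} We have $G\simeq\mathrm{PGO}^+(A,\sigma)$ for a central simple $F$-algebra $A$ of degree $2n$ with an orthogonal involution $\sigma$. The class of $A$ is killed by $2$. By Lemma \ref{FirstStep}(1), it is split by a $2$-elementary extension $L/F$. We enlarge $L$ by a square root of the discriminant of $\sigma$, which is an element of $F^\times/F^{\times2}$; the extension $L/F$ remains $2$-elementary. Then $\sigma_L$ is adjoint to a quadratic form $q$ over $L$ of even dimension and trivial signed discriminant. Thus $q\in I^2(L)$. By Theorem \ref{Vanishing}(4), the form $q$ is hyperbolic over $\Fab$. Hence $G$ is split over $\Fab$.

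\smallskip
\emph{Types $G_2$, $F_4$, $E_6$, $E_7$, ${}^3D_4$ and ${}^6D_4$.} Let $G_0$, $Z$ and $\gamma$ be as in \ref{TitsClass}. We claim that $\delta(\gamma)$ vanishes over an elementary extension $L/F$.
\begin{itemize}
\item In types $G_2$ and $F_4$, we take $L=F$.
\item In type $E_7$, we apply Lemma \ref{FirstStep}(1) with $E=F$ and $\ell=2$.
\item In type $E_6$, let $E/F$ be an extension of degree at most $2$ with $Z_E\simeq\mu_3$. Lemma \ref{FirstStep}(1) gives a $3$-elementary extension $L/F$ such that $\delta(\gamma)$ vanishes over $EL$. The map $H^2(L,Z)\to H^2(EL,Z)$ is injective, since $[EL:L]$ is prime to $3$. Hence $\delta(\gamma)_L=0$.
\item In types ${}^3D_4$ and ${}^6D_4$, let $E/F$ be the cubic extension of \ref{TitsClass}. The diagonal map $\mu_2\to R_{E/F}(\mu_2)$ is a section of the norm, so $Z$ is a direct summand of $R_{E/F}(\mu_2)$. If $L/F$ is $2$-elementary, then $E\otimes_FL=EL$, and Shapiro's lemma gives a natural injection $H^2(L,Z)\to H^2(EL,\mu_2)$. We apply Lemma \ref{FirstStep}(1) to the image of $\delta(\gamma)$ in $H^2(E,\mu_2)$.
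\end{itemize}
This proves the claim. Consequently $\gamma_L$ lifts to a class $\xi\in H^1(L,G_0)$. By Theorem \ref{Vanishing}(3), the invariant $r(\xi)$ vanishes over $\Fab$. The group $(G_0)_{\Fab}$ is of one of the types listed in Theorem \ref{RostKernel}, so $\xi$ is trivial over $\Fab$. Then $\gamma$ is trivial over $\Fab$, and $G$ is quasi-split over this field.
\end{proof}

\subsection{Torsors}

\begin{Lem}\label{Borel}
Let $G$ be a connected reductive group over a field $K$, with a Borel subgroup $B$ and a maximal torus $T\subset B$ such that $H^1(K,T)=0$. Let $X$ be a $G$-torsor over $K$. If the twist of $G$ by $X$ is quasi-split, then $X$ is trivial.
\end{Lem}
\begin{proof}
The quotient $X/B$ is the variety of Borel subgroups of the twisted group, so it has a $K$-point. The fiber of $X\to X/B$ over this point is a $B$-torsor. It is trivial, because $B$ is an extension of $T$ by a unipotent group, and unipotent groups have trivial $H^1$ in characteristic zero.
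\end{proof}

\begin{Par}\label{Reduction}
Let $G$ be a connected linear algebraic group over an algebraically closed field $k$, with factors $G_1,\dots,G_s$. Let $F/k$ be an extension and $\xi\in H^1(F,G)$. Twisting $G_i$ by the image of $\xi$ gives an absolutely simple $F$-group $G_i^\xi$ of the same type as $G_i$.

If an extension $K/F$ splits every $G_i^\xi$, then it splits $\xi$. Indeed, Lemma \ref{Borel} applies to the split reductive group $G/R_u(G)$ and shows that the image of $\xi$ in $H^1(K,G/R_u(G))$ is trivial. So $\xi_K$ comes from $H^1(K,R_u(G))$, which is trivial.
\end{Par}

\begin{The}\label{Main}
Let $G$ be a connected linear algebraic group over an algebraically closed field $k$, without a factor of type $E_8$. For any extension $F/k$, every class $\xi\in H^1(F,G)$ is split by a finite abelian extension of $F$.
\end{The}
\begin{proof}
The groups $G_i^\xi$ are inner forms of split groups, and none is of type $E_8$. They are split over $\Fab$ by Theorem \ref{QuasiSplit}. We conclude by \ref{Reduction}.
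\end{proof}

The same holds for simple groups which are not defined over an algebraically closed subfield.

\begin{Cor}
Let $F$ be a field containing all roots of unity and $G$ an absolutely almost simple $F$-group, not of type $E_8$. Every $G$-torsor over $F$ is split by a finite abelian extension of $F$.
\end{Cor}
\begin{proof}
By Theorem \ref{QuasiSplit}, both $G$ and its twist by the torsor are quasi-split over $\Fab$. Let $T$ be a maximal torus of a Borel subgroup of $G_{\Fab}$. Outside type ${}^6D_4$, the torus $T$ is split. In type ${}^6D_4$, the group $G$ is simply connected or adjoint, so the character group of $T$ has a basis permuted by the Galois group. In both cases $H^1(\Fab,T)=0$, and Lemma \ref{Borel} applies.
\end{proof}

\section{Groups of type $E_8$}\label{SecE8}

\subsection{Invariants of degree three and five}

We write $E_8$ for the split group of that type. Its Rost invariant is killed by $60$ (see \cite{GMS03}). We say that a class $\xi\in H^1(K,E_8)$ is \emph{split at a prime $p$} if it is split by a finite extension of $K$ of degree prime to $p$. We recall the known criteria.

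\begin{The}\label{E8Facts}
Let $K$ be a field and $\xi\in H^1(K,E_8)$.
\begin{enumerate}
\item The class $\xi$ is split at every prime $p\geq7$.
\item If $r(\xi)=0$, then $\xi$ is split at $3$ and at $5$.
\item If $r(\xi)=0$, there is an invariant $u(\xi)\in H^5(K,\ZZ/2)$, natural in $K$, which vanishes if and only if $\xi$ is split at $2$.
\end{enumerate}
\end{The}
\begin{proof}
For 1, see \cite{Tit92}. Assertion 2 is due to Chernousov: see \cite{Che94} for the prime $5$, and \cite{Che10} for the prime $3$ (see also \cite{GPS16}). Assertion 3 is a theorem of Semenov \cite{Sem16}.
\end{proof}

\subsection{Zero-cycles of degree one}

\begin{Pro}\label{E8}
Let $F$ be a field containing all roots of unity and $\xi\in H^1(F,E_8)$. Then $\xi_{\Fab}$ is split at every prime.
\end{Pro}
\begin{proof}
Write $r(\xi)=r_2+r'$ with $4r_2=0$ and $15r'=0$. The exact sequences
\[0\to\ZZ/m\to\QQ/\ZZ(2)\xrightarrow{\ m\ }\QQ/\ZZ(2)\to0\]
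show that $r_2$ comes from $H^3(F,\ZZ/4)$ and $r'$ from $H^3(F,\ZZ/15)$. By Lemma \ref{FirstStep}(2), the class $r_2$ vanishes over a $2$-elementary extension $L/F$. By Theorem \ref{NormResidue}, the class $r'$ vanishes over an extension $L'/F$ generated by finitely many $15$-th roots of elements of $F$.

Put $M=LL'\subset\Fab$. Then $r(\xi_M)=0$, so $u=u(\xi_M)\in H^5(M,\ZZ/2)$ is defined. The extension $M/L$ is Galois of odd degree. Its Galois group fixes $\xi_M$, hence fixes $u$ by naturality. Therefore
\[\res_{M/L}(\cores_{M/L}u)=\sum_{\sigma\in\Gal(M/L)}\sigma u=[M:L]\,u=u.\]
So $u$ comes from $H^5(L,\ZZ/2)$, and it vanishes over $\Fab$ by Theorem \ref{Vanishing}(2). We have shown that $r(\xi_{\Fab})=0$ and $u(\xi_{\Fab})=0$. We conclude by Theorem \ref{E8Facts}.
\end{proof}

\begin{The}\label{ZeroCycle}
Let $G$ be a connected linear algebraic group over an algebraically closed field $k$, let $F/k$ be an extension and let $X$ be a $G$-torsor over $F$. There is a finite abelian extension $F'/F$ such that $X_{F'}$ has a zero-cycle of degree one.
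\end{The}
\begin{proof}
Let $\xi$ be the class of $X$, and keep the notation of \ref{Reduction}. Fix a prime $p$, and let $K_p$ be the fixed field of a Sylow $p$-subgroup of $\Gal(\overline F/\Fab)$. Every finite extension of $\Fab$ of degree prime to $p$ embeds in $K_p$ over $\Fab$. Hence $K_p$ splits every $G_i^\xi$: we use Proposition \ref{E8} for the factors of type $E_8$, and Theorem \ref{QuasiSplit} for the others.

By \ref{Reduction}, the torsor $X$ has a $K_p$-point. So $X_{\Fab}$ has a closed point of degree prime to $p$. As $p$ is arbitrary, $X_{\Fab}$ has a zero-cycle of degree one. This cycle involves finitely many points, and therefore descends to a finite subextension of $\Fab/F$.
\end{proof}

\begin{Cor}\label{Serre}
Let $k$ be an algebraically closed field and $F/k$ an extension. Assume that every $E_8$-torsor over $\Fab$ with a zero-cycle of degree one is trivial. Then, for every connected linear algebraic group $G$ over $k$, every $G$-torsor over $F$ is split by a finite abelian extension of $F$.
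\end{Cor}
\begin{proof}
By Proposition \ref{E8} and the assumption, $\Fab$ splits the groups $G_i^\xi$ of type $E_8$. It splits the others by Theorem \ref{QuasiSplit}, and \ref{Reduction} applies.
\end{proof}

\begin{Rem}
No assumption is needed for an $E_8$-torsor which admits a reduction to a proper connected $k$-subgroup of $E_8$, since Theorem \ref{Main} applies to that subgroup. This covers all torsors whose twisted group is isotropic, as they reduce to a proper parabolic subgroup.
\end{Rem}

\section{Applications}\label{SecApp}

\subsection{Uniform bounds}

Our use of the norm residue theorem gives no control on the number of radicals. A specialization argument shows that a bound exists.

\begin{Cor}
Let $k$ and $G$ be as in Theorem \ref{Main}. There are integers $m$ and $s$, depending only on $G$, such that every $G$-torsor over every extension $F/k$ is split by a field $F(\sqrt[m]{a_1},\dots,\sqrt[m]{a_s})$ with $a_i\in F^\times$.
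\end{Cor}
\begin{proof}
Choose an embedding $G\subset\mathrm{GL}_N$ and put $Y=\mathrm{GL}_N/G$. We apply Theorem \ref{Main} to the generic fiber of the $G$-torsor $\mathrm{GL}_N\to Y$. By Kummer theory, this fiber is split by a field $k(Y)(\sqrt[m]{f_1},\dots,\sqrt[m]{f_s})$ with $f_i\in k(Y)^\times$. The algebra
\[k(Y)[t_1,\dots,t_s]/(t_1^m-f_1,\dots,t_s^m-f_s)\]
is a product of copies of that field. Hence there is a dense open subset $U\subset Y$, on which the $f_i$ are invertible, such that the torsor becomes trivial on the cover of $U$ defined by the equations $t_i^m=f_i$.

Let $X$ be a $G$-torsor over $F$. Since $H^1(F,\mathrm{GL}_N)$ is trivial, $X$ is isomorphic to the fiber over some point $y\in Y(F)$. We may replace $y$ by any point of its $\mathrm{GL}_N(F)$-orbit. This orbit is Zariski dense, so we may assume $y\in U(F)$. We then take $a_i=f_i(y)$.
\end{proof}

\subsection{Homogeneous varieties and arbitrary base fields}

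\begin{Cor}
Let $F$ be a field containing all roots of unity and $G$ an absolutely almost simple $F$-group, not of type $E_8$. Every projective homogeneous $G$-variety has a point over a finite abelian extension of $F$.
\end{Cor}
\begin{proof}
A projective homogeneous variety under a quasi-split group has a rational point. The result thus follows from Theorem \ref{QuasiSplit}.
\end{proof}

We end with a statement which needs no roots of unity in the base field.

\begin{Cor}\label{Metabelian}
Let $F$ be any field of characteristic zero and $G$ an absolutely almost simple $F$-group, not of type $E_8$. Then $G$ is split by a finite Galois extension of $F$ whose Galois group has an abelian commutator subgroup.
\end{Cor}
\begin{proof}
Let $F_1$ be the extension of $F$ generated by all roots of unity. By Theorem \ref{QuasiSplit}, the group $G$ is quasi-split over $F_1^{\mathrm{ab}}$, which is a metabelian Galois extension of $F$. Let $E/F$ be the Galois extension cut out by the Galois action on the Dynkin diagram. Its group embeds in the symmetric group $S_3$, so it is metabelian too. The compositum $EF_1^{\mathrm{ab}}$ is then metabelian over $F$, and it splits $G$. So does one of its finite Galois subextensions.
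\end{proof}

\end{document}
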